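\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ga}{\alpha}
\newcommand{\gb}{\beta}
\newcommand{\gw}{\omega}
\newcommand{\gl}{\lambda}
\newcommand{\gs}{\sigma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\stab}{\mathrm{stab}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hs}{\mathrm{HS}}
\newcommand{\womc}{\mathrm{MC}_{\mathrm{WO}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Virtual pliability and the axiom of multiple choice\footnote{2020 AMS subject classification 03E25, 03E35, 22F05.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
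We show that in ZF, multiple choice for all well-orderable families does not imply choice for countable families of pairs. In particular, dependent multiple choice does not imply dependent choice, and countable multiple choice does not imply countable choice.
\end{abstract}

\section{Introduction}

This paper concerns the difference between choosing one element of a set and choosing finitely many. The axiom of multiple choice asserts that on every family of nonempty sets there is a function which assigns to each member a nonempty finite subset of it. In ZF, it is equivalent to the Axiom of Choice. In ZFA it is much weaker: it holds in the second Fraenkel model, where a countable family of pairs has no choice function \cite{levy}, \cite[Chapter 9]{jech:choice}. We determine what happens in ZF for three restrictions of the axiom.

\begin{definition}
(ZF)
\begin{enumerate}
\item \emph{Countable multiple choice}, CMC, is the axiom of multiple choice for countable families;
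\item \emph{well-ordered multiple choice}, $\womc$, is the axiom of multiple choice for well-orderable families;
\item \emph{dependent multiple choice}, DMC, is the following statement. If $R$ is a relation on a nonempty set $X$ and every $x\in X$ has a $y\in X$ with $x\mathrel{R}y$, then there is a sequence $\langle F_n\colon n\in\gw\rangle$ of nonempty finite subsets of $X$ such that for all $n$, every $x\in F_n$ has a $y\in F_{n+1}$ with $x\mathrel{R}y$.
\end{enumerate}
\end{definition}

\noindent DMC was introduced by Blass \cite{blass}, who showed that it implies Urysohn's lemma. Fossy and Morillon \cite{fossy} proved that it is equivalent to the Baire category theorem for compact Hausdorff spaces. The Baire category theorem for complete metric spaces is equivalent to the axiom of dependent choices, DC \cite{blair}. It is a long-standing problem whether DMC implies DC in ZF, and whether CMC implies countable choice in ZF; see \cite{fossy, herrlich, howard} for background. All earlier separations known to us use atoms. Our main theorem answers both questions in the negative.

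\begin{definition}
(ZF) A \emph{Russell sequence} is a sequence $\langle K_n\colon n\in\gw\rangle$ of two-element sets such that no infinite subsequence of it has a choice function.
\end{definition}

\begin{theorem}
\label{theoremA}
If ZF is consistent, then so is ZF together with $\womc$, DMC, and the existence of a Russell sequence.
\end{theorem}

\noindent Thus the two classical forms of the Baire category theorem are not equivalent in ZF. The compact form does not even imply that Dedekind-finite sets are finite.

Section~\ref{pliablesection} develops the tool for verifying $\womc$. It comes from the work of Young and Zapletal \cite{young}. They call a non-archimedean Polish group \emph{pliable} if every open subgroup $\Delta$ has an open subgroup $\Sigma$ which is contained in some $\Delta$-conjugate of any given open subgroup. They prove that pliability of an automorphism group is equivalent to well-ordered choice in its permutation model, building on the cofinal orbits of \cite{zapletal}. We relax containment to containment up to finite index, and we localize it to a forcing condition.

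\begin{definition}
\label{pliabledefinition}
Let $\langle P,\Gamma,\F\rangle$ be a symmetric system.
\begin{enumerate}
\item Let $\Sigma,\Theta\subseteq\Gamma$ be subgroups and $r\in P$. Then $\Sigma$ is \emph{virtually contained in $\Theta$ at $r$} if $\Sigma$ has a subgroup $\Sigma_0$ of finite index with the following property: whenever $\delta\in\Sigma_0$ and $\delta\cdot r$ is compatible with $r$, there is $\theta\in\Theta$ such that $\theta\cdot s=\delta\cdot s$ for all $s\leq r$.
\item The system is \emph{virtually pliable} if for all $\Delta\in\F$ and $p\in P$ there are $\Sigma\in\F$ and $p'\leq p$ with the following property: for all $\Theta\in\F$ and $q\leq p'$ there are $\gamma\in\Delta$ and a common lower bound $r$ of $q$ and $\gamma\cdot q$ such that $\Sigma$ is virtually contained in $\gamma\Theta\gamma^{-1}$ at $r$.
\end{enumerate}
\end{definition}

\begin{theorem}
\label{theoremB}
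Every symmetric extension by a virtually pliable system satisfies $\womc$.
\end{theorem}

Sections~\ref{graphsection} and~\ref{modelsection} construct the system we need.

\begin{theorem}
\label{theoremC}
There is a virtually pliable system whose symmetric extensions contain a Russell sequence of elements of $V_{\gw+\gw}$.
\end{theorem}

\noindent The obstacle is that distinct pure sets differ in an element. One application of multiple choice therefore reduces the problem of choosing from a pair to the problem of ordering a finite set of smaller rank, and the problem disappears once the reals are reached. We place the $n$-th pair $n$ levels above the reals. Supports are indexed by rationals, and the support indexed by $a$ leaves the $n$-th pair at a height which tends to infinity with $n$. These height functions form a generic chain, decreasing in $a$ modulo finite. As in the pliable group of \cite{young}, an order automorphism of $\Q$ can compress any support into a prescribed one while fixing an initial segment. Finitely many coordinates are left over, and there we pay with a finite index.

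Three other classical ideas are used: coding a structure by iterated sets of Cohen reals \cite{plotkin, monro}, Gaifman's iterated ultrapowers \cite[Section 6.5]{chang}, and forcing a chain in the eventual domination order with finite conditions \cite{laver}.

Section~\ref{finalsection} works in ZF. It completes the proof of Theorem~\ref{theoremA} and shows that both the length and the rank of our counterexample are forced on us.

\begin{theorem}
\label{theoremD}
\textnormal{(ZF)} Assume $\womc$. Then
\begin{enumerate}
\item DMC holds;
\item for every $k\in\gw$, every well-orderable family of nonempty subsets of $V_{\gw+k}$ has a choice function;
\item if every countable family of nonempty finite sets has a choice function, then so does every well-orderable family of nonempty sets.
\end{enumerate}
\end{theorem}

We work in ZFC except in Section~\ref{finalsection}. A \emph{symmetric system} $\langle P,\Gamma,\F\rangle$ consists of a poset $P$, a group $\Gamma$ acting on it by automorphisms, and a filter $\F$ of subgroups of $\Gamma$ closed under conjugation. The action extends to $P$-names. A name $\tau$ belongs to the class $\hs$ if $\stab(\tau)\in\F$ and all names occurring in $\tau$ belong to $\hs$. For a generic filter $G$, the \emph{symmetric extension} $W=\{\tau^G\colon\tau\in\hs\}$ is a transitive model of ZF containing the ground model. We have $(\gamma\cdot\tau)^G=\tau^{\gamma^{-1}\cdot G}$, and $p\Vdash\phi(\tau)$ holds if and only if $\gamma\cdot p\Vdash\phi(\gamma\cdot\tau)$. For all this see \cite[Chapter 5]{jech:choice}. We write $\aut(\Q)$ for the group of order automorphisms of the rationals, and intervals are intervals of $\Q$.

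\section{Virtually pliable systems}
\label{pliablesection}

We begin with Theorem~\ref{theoremB}.

\begin{theorem}
Every symmetric extension by a virtually pliable system satisfies $\womc$.
\end{theorem}

\begin{proof}
Let $\langle P,\Gamma,\F\rangle$ be the system. The finite sets will be obtained from the following claim.

\begin{claim}
\label{finiteclaim}
Suppose that $\tau\in\hs$, $r\in P$, and $\Sigma\in\F$ is virtually contained in $\stab(\tau)$ at $r$. Then $\eta=\{\langle\delta\cdot\tau,\delta\cdot r\rangle\colon\delta\in\Sigma\}$ belongs to $\hs$, it is fixed by $\Sigma$, and it is forced to be finite.
\end{claim}

\begin{proof}
Only finiteness needs an argument. Let $\Sigma_0$ witness the virtual containment. Suppose that $\delta\in\Sigma_0$ and $\delta\cdot r$ is compatible with $r$, and let $\theta\in\stab(\tau)$ agree with $\delta$ below $r$. If $G$ is a generic filter containing $\delta\cdot r$, then $\delta^{-1}\cdot G=\theta^{-1}\cdot G$, so $(\delta\cdot\tau)^G=(\theta\cdot\tau)^G=\tau^G$. Thus $\delta\cdot r\Vdash\delta\cdot\tau=\tau$.

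Now let $G$ be any generic filter. Let $\delta_0,\delta_1\in\Sigma$ belong to the same left coset of $\Sigma_0$, with $\delta_0\cdot r$ and $\delta_1\cdot r$ both in $G$. The previous paragraph applies to $\delta=\delta_0^{-1}\delta_1$. Translating its conclusion by $\delta_0$ gives $\delta_1\cdot r\Vdash\delta_1\cdot\tau=\delta_0\cdot\tau$. Therefore each coset contributes at most one element to $\eta^G$.
\end{proof}

\noindent Let $G$ be generic and let $W$ be the symmetric extension. Let $f\in W$ be a function on an ordinal $\kappa$ whose values are nonempty sets. Choose a name $\dot f\in\hs$ for $f$ and a condition $p\in G$ forcing these properties, and let $\Delta=\stab(\dot f)$. By genericity, there are $p'\leq p$ in $G$ and $\Sigma\in\F$ as in Definition~\ref{pliabledefinition}(2). Virtual containment passes to subgroups of $\Sigma$, so we may assume that $\Sigma\subseteq\Delta$.

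In the ground model, list the conditions below $p'$ as $\langle q_\xi\colon\xi\in\mu\rangle$. For $\ga\in\kappa$ and $\xi\in\mu$, choose $q\leq q_\xi$ and $\tau\in\hs$ such that $q\Vdash\tau\in\dot f(\check\ga)$. Apply virtual pliability to $\Theta=\stab(\tau)$ and $q$ to obtain $\gamma\in\Delta$ and $r_{\ga\xi}\leq q,\gamma\cdot q$. Put $\tau_{\ga\xi}=\gamma\cdot\tau$. Then $r_{\ga\xi}\Vdash\tau_{\ga\xi}\in\dot f(\check\ga)$, and $\Sigma$ is virtually contained in $\stab(\tau_{\ga\xi})$ at $r_{\ga\xi}$. Let $\eta_{\ga\xi}$ be the name given by Claim~\ref{finiteclaim}.

All these names are fixed by $\Sigma$, so the array $\langle\eta_{\ga\xi}^G\colon\ga\in\kappa,\xi\in\mu\rangle$ belongs to $W$. Since $\Sigma$ fixes $\dot f$, each $\eta_{\ga\xi}^G$ is a finite subset of $f(\ga)$. For every $\ga$, the conditions $r_{\ga\xi}$ are dense below $p'$, so one of them belongs to $G$, and the corresponding set $\eta^G_{\ga\xi}$ is nonempty. In $W$, assign to $\ga$ the first nonempty set in its row of the array.
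\end{proof}

\section{Graded graphs}
\label{graphsection}

In this section we build a graph which will later serve as the membership relation on a tower of sets.

\begin{definition}
A \emph{graded graph} is a graph whose vertex set $B$ is partitioned into levels $B_k$ for $k\in\gw$, so that every edge connects two consecutive levels. Isomorphisms are required to preserve levels, and subgraphs are induced. An \emph{involution} is an automorphism $\gs$ with $\gs^2=\id$. If $T\subseteq B$ is $\gs$-invariant and $d$ is an integer, put
\[T[d]=\{x\in T\colon \gs x=x\text{ or the level of }x\text{ is at least }d\}.\]
\end{definition}

\noindent The set $T[d]$ is $\gs$-invariant, it grows as $d$ decreases, and it equals $T$ if $d\leq 0$.

Finite graded graphs with an involution form a Fra{\"\i}ss{\'e} class: to amalgamate, take the union and add no edges. Let $\langle B,\gs\rangle$ be its limit. Thus, any finite graded graph with an involution which extends a finite $\gs$-invariant set $T\subset B$ embeds into $\langle B,\gs\rangle$ over $T$.

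Given such a set $T$, a number $k$, and a set $C\subseteq T$ contained in the levels adjacent to $k$, we can extend $T$ by two vertices of level $k$ which are exchanged by the involution and have neighborhoods $C$ and $\gs C$. This has three consequences. First, $\gs$ moves a vertex on every level. Second, distinct vertices of $B_{k+1}$ have distinct sets of neighbors in $B_k$. Third, by a back-and-forth argument, every isomorphism between finite subgraphs of $B$ extends to an automorphism of the graded graph $B$. This automorphism need not commute with $\gs$.

The next proposition is the combinatorial core of the paper. Any finite set can be moved to a position where $\gs$ acts trivially on its low levels, at the cost of a single level.

\begin{proposition}
\label{foldingproposition}
Let $S\subseteq T$ be finite $\gs$-invariant subsets of $B$ and let $d\in\gw$. There is an automorphism $g$ of the graded graph $B$ which is the identity on $S[d]$ and maps $T\setminus S[d]$ into $B[d-1]\setminus T$.
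\end{proposition}

\begin{proof}
Write $C=S[d]$ and $D=T\setminus C$. For each $x\in D$ add to $T$ new vertices $x_0,x_1$ on the level of $x$. They are equal if this level is smaller than $d-1$, and distinct otherwise. Extend $\gs\restriction T$ so that it exchanges $x_0$ and $x_1$. Keep the edges of $T$ and add the following ones:
\begin{itemize}
\item $\{x_0,y_0\}$ and $\{x_1,y_1\}$, for every edge $\{x,y\}$ with $x,y\in D$;
\item $\{x_0,c\}$ and $\{x_1,\gs c\}$, for every edge $\{x,c\}$ with $x\in D$ and $c\in C$.
\end{itemize}
The result is a finite graded graph with an involution which extends $T$. We may therefore regard it as a $\gs$-invariant subgraph of $B$.

Let $j$ be the map on $T$ which is the identity on $C$ and sends $x\in D$ to $x_0$. It sends edges to edges, and we check that its range contains no additional edge. If $\{x_1,y_1\}$ lies in the range, then $x_1=x_0$ and $y_1=y_0$, so it is the image of $\{x,y\}$. If $\{x_1,\gs c\}$ lies in the range, then $x_1=x_0$, so the level of $x$ is smaller than $d-1$ and the level of $c$ is smaller than $d$. Since $c\in S[d]$, it follows that $\gs c=c$, and the edge is the image of $\{x,c\}$.

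Thus $j$ is an isomorphism onto its range. Each $x_0$ belongs to $B[d-1]\setminus T$, so any automorphism $g$ extending $j$ works.
\end{proof}

To obtain pliability, we replace the finite sets with a chain of sets indexed by $\Q$, on which $\aut(\Q)$ acts. Given an increasing chain $\langle S_a\colon a\in\Q\rangle$ of subsets of a graded graph, call an automorphism $g$ \emph{bounded} if for every $a$ there is $b$ such that $gS_a\cup g^{-1}S_a\subseteq S_b$. Bounded automorphisms form a group.

\begin{proposition}
\label{keyproposition}
There are a graded graph $A$ with an involution $\gs$, an action of $\aut(\Q)$ on $A$ by automorphisms commuting with $\gs$, and an increasing chain $\langle S_a\colon a\in\Q\rangle$ of $\gs$-invariant sets with union $A$, such that
\begin{enumerate}
\item for $\pi\in\aut(\Q)$ and $a\in\Q$ we have $\pi S_a=S_{\pi(a)}$, and if $\pi$ is the identity on $(-\infty,a]$, then it fixes $S_a$ pointwise;
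\item distinct vertices of $A_{k+1}$ have distinct sets of neighbors in $A_k$;
\item for every $k$ there is a vertex $y_k\in A_k\cap\bigcap_aS_a$ with $\gs y_k\neq y_k$;
\item for all rationals $a\leq c<b$ and all $d\in\gw$, there is a bounded automorphism which is the identity on $S_a[d]$ and maps $S_c\setminus S_a[d]$ into $S_b[d-1]\setminus S_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $B$ as an increasing union of finite $\gs$-invariant sets $T_j$ for $j\in\gw$. Fix a nonprincipal ultrafilter $U$ on $\gw$, and let $\forall^Uj\ \phi(j)$ mean that $\{j\colon\phi(j)\}\in U$. Suppose that a statement $\phi(i)$ about points $i\in\gw^\Q$ depends only on the coordinates $a_1<\dots<a_m$. Say that it holds \emph{almost everywhere} if
\[\forall^Ui(a_1)\ \forall^Ui(a_2)\dots\forall^Ui(a_m)\ \phi(i).\]
Superfluous coordinates do not affect this notion. It commutes with negation and conjunction, and it is invariant under the substitution $i\mapsto i\circ\pi$ for $\pi\in\aut(\Q)$.

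Let $A_k$ be the set of functions $f\colon\gw^\Q\to B_k$ depending on finitely many coordinates, modulo equality almost everywhere. Let $A=\bigcup_kA_k$. Connect $[f]$ and $[f']$ if $f(i)$ and $f'(i)$ are connected almost everywhere, and put
\[\gs[f]=[i\mapsto\gs f(i)],\qquad \pi[f]=[i\mapsto f(i\circ\pi)].\]
This defines an involution and an action of $\aut(\Q)$ commuting with it. Finally, let
\[S_a=\{[f]\in A\colon f(i)\in T_{i(a)}\text{ almost everywhere}\}.\]
These sets are $\gs$-invariant and satisfy $\pi S_a=S_{\pi(a)}$.

\begin{claim}
\label{supportclaim}
If $f$ depends only on coordinates smaller than $b$, then $[f]\in S_b$. Every element of $S_a$ has a representative depending only on coordinates $\leq a$.
\end{claim}

\begin{proof}
In the first sentence, $b$ is the last coordinate to be quantified, and each value of $f$ belongs to all but finitely many sets $T_j$.

For the second sentence, let $[f]\in S_a$. Choose a finite set of coordinates which contains $a$ and on which $f$ depends. Write $f(s,t)$, where $s$ lists the coordinates $\leq a$ and $t$ the remaining ones. For almost every $s$, the value $f(s,t)$ lies in the finite set $T_{s(a)}$ for almost every $t$. For such $s$, a single value $f'(s)$ is attained for almost every $t$. Define $f'(s)$ arbitrarily on the same level for the other $s$. Then $[f']=[f]$.
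\end{proof}

\noindent The claim shows that the sets $S_a$ increase and cover $A$, and that (1) holds. For (2), choose pointwise a vertex of $B_k$ adjacent to exactly one of the two values. For (3), use constant functions.

For (4), let $g_{jl}$ be the automorphism given by Proposition~\ref{foldingproposition} for $T_j\subseteq T_l$ and $d$ if $j\leq l$, and the identity otherwise. Define an automorphism of $A$ by
\[g[f]=[i\mapsto g_{i(a)i(c)}f(i)].\]
Its inverse is defined in the same way from the inverses of the maps $g_{jl}$. By Claim~\ref{supportclaim}, both $g$ and $g^{-1}$ map $S_{c'}$ into $S_{b'}$ whenever $c\leq c'<b'$. Hence $g$ is bounded and $gS_c\subseteq S_b$. Since $i(a)\leq i(c)$ almost everywhere, Proposition~\ref{foldingproposition} applied pointwise shows that $g$ is the identity on $S_a[d]$ and maps $S_c\setminus S_a[d]$ into $A[d-1]\setminus S_c$.
\end{proof}

\section{The model}
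\label{modelsection}

This section proves Theorem~\ref{theoremC}. Fix the objects provided by Proposition~\ref{keyproposition}. For a finite set $\gl\subset\Q$ and $a\in\Q$, write $d_a(\gl)=|\gl\cap(a,\infty)|$.

\begin{definition}
Let $Z$ be the set of all sequences $\langle\gl_n,u_n\colon n\in\gw\rangle$ with $\gl_n\in[\Q]^n$ and $u_n\colon A_0\times\gw\to2$. A \emph{basic set} of \emph{length} $N$ is specified by
\begin{enumerate}
\item a \emph{stem}, which prescribes $\gl_n$ for all $n<N$;
\item finite partial functions $s_n$ from $A_0\times\gw$ to $2$, for $n<N$;
\item a finite set $J$ of nonempty open intervals.
\end{enumerate}
It consists of the points of $Z$ with the prescribed stem such that $s_n\subset u_n$ for all $n<N$, and $\gl_n$ meets every interval in $J$ for all $n\geq N$. The poset $P$ consists of the nonempty unions of basic sets, ordered by inclusion.
\end{definition}

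\noindent A point of a basic set belongs to basic subsets of every greater length, with the same intervals and partial functions. It follows that the basic sets form a basis for a topology. A basic set with $|J|\leq N$ is nonempty. We will use the following two consequences.

\begin{enumerate}
\item[(P1)] For every $p\in P$ and every nonempty open interval $I$ there is a finite set $J\ni I$ such that $p$ contains nonempty basic sets of all sufficiently large lengths with the set of intervals $J$.
\item[(P2)] Two basic sets of length $N$ are compatible in $P$ if they have the same stem, their partial functions are compatible, and they use at most $N$ intervals altogether.
\end{enumerate}

\begin{definition}
The group $\Gamma$ consists of the permutations $\gamma$ of $[\Q]^{<\aleph_0}\times A$ of the form $\gamma(\gl,x)=(\gamma\gl,\gamma_\gl x)$, where
\begin{enumerate}
\item $\gl\mapsto\gamma\gl$ is a permutation of $[\Q]^{<\aleph_0}$ preserving cardinality;
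\item each $\gamma_\gl$ is a bounded automorphism of $A$, and there are only finitely many distinct ones among them;
\item there is $\pi\in\aut(\Q)$ such that for all sufficiently large $n$, $\gamma$ \emph{acts as $\pi$ at $n$}: that is, $\gamma(\gl,x)=(\pi''\gl,\pi x)$ for all $\gl\in[\Q]^n$ and $x\in A$.
\end{enumerate}
\end{definition}

\noindent The group acts on $Z$: the element $\gamma$ replaces each pair $\gl_n,u_n$ with $\gamma\gl_n,u_n\circ(\gamma_{\gl_n}^{-1}\times\id)$. It maps a sufficiently long basic set onto a basic set of the same length, moving the stem and the partial functions by this rule and the intervals by $\pi$. Thus $\Gamma$ acts on $Z$ by homeomorphisms, and on $P$ by automorphisms.

\begin{definition}
Let $\delta\in\Gamma$, $a\in\Q$, and $n\in\gw$.
\begin{enumerate}
\item $\delta$ is \emph{$a$-trivial at $n$} if for all $\gl\in[\Q]^n$, $\delta\gl=\gl$ and $\delta_\gl$ is the identity on $S_a$;
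\item $\delta$ is \emph{$a$-tame at $n$} if there is $e\in2$ such that for all $\gl\in[\Q]^n$, the sets $\delta\gl$ and $\gl$ have the same intersection with $(-\infty,a]$, and $\delta_\gl$ agrees with $\gs^e$ on $S_a[d_a(\gl)]$;
\item $H(a,N)$ is the set of elements of $\Gamma$ which are $a$-tame at every $n$ and $a$-trivial at every $n<N$.
\end{enumerate}
\end{definition}

\noindent In (2), we have $d_a(\gl)\leq n$, so $y_n\in S_a[d_a(\gl)]$. The number $e$ is therefore unique, and we call it the \emph{sign} of $\delta$ at $n$. We also have $d_a(\delta\gl)=d_a(\gl)$, and the sets $S_a[d]$ are $\gs$-invariant. It follows that $H(a,N)$ is a subgroup of $\Gamma$, and the sign at $n$ is a homomorphism from it to $\mathbb{Z}/2\mathbb{Z}$.

If $a\leq b$, then $S_a[d_a(\gl)]\subseteq S_b[d_b(\gl)]$. Thus $b$-tameness implies $a$-tameness, and the groups $H(a,N)$ decrease as $a$ and $N$ increase. Let $\F$ be the filter they generate.

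\begin{proposition}
\label{normalproposition}
\begin{enumerate}
\item If $\gamma$ acts as $\pi$ at $n$, $\pi(a)\leq b$, and $\delta$ is $b$-tame at $n$, then $\gamma^{-1}\delta\gamma$ is $a$-tame at $n$.
\item $\langle P,\Gamma,\F\rangle$ is a symmetric system.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), note that $\delta$ is $\pi(a)$-tame at $n$. The map $\pi$ commutes with $\gs$, carries $(-\infty,a]$ onto $(-\infty,\pi(a)]$, and carries $S_a[d_a(\gl)]$ onto $S_{\pi(a)}[d_{\pi(a)}(\pi''\gl)]$. The conclusion follows.

For (2), let $\gamma\in\Gamma$ and $a\in\Q$. Let $N$ be any number such that $\gamma$ acts as $\pi$ at all $n\geq N$. Choose $b\geq\pi(a)$ such that $\gamma_\gl S_a\subseteq S_b$ for all $\gl$. If $\delta\in H(b,N)$, then $\gamma^{-1}\delta\gamma$ is $a$-trivial at all $n<N$ by the choice of $b$, and $a$-tame at all $n\geq N$ by (1). Hence $H(b,N)\subseteq\gamma H(a,N)\gamma^{-1}$.
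\end{proof}

\begin{theorem}
\label{pliabletheorem}
The system $\langle P,\Gamma,\F\rangle$ is virtually pliable.
\end{theorem}

\begin{proof}
Let $\Delta\in\F$ and $p\in P$ be given. Find $a$ and $N_0$ such that $H(a,N_0)\subseteq\Delta$, and let $b=a+1$. By (P1), there is a nonempty basic set $p'\leq p$ of some length $N_1\geq N_0$ which has $(a,b)$ among its intervals. We show that $p'$ and $\Sigma=H(b,N_1)$ are as required.

Let $\Theta\in\F$ and $q\leq p'$. It does no harm to shrink $\Theta$ and $q$. By (P1), we may therefore assume the following:
\begin{itemize}
\item $q$ is a basic set of length $N\geq N_1$ with at most $N/2$ intervals;
\item $\Theta=H(c,N)$ for some $c>a$;
\item the finite set $E\subset A_0$ of vertices mentioned in the partial functions of $q$ is a subset of $S_c$.
\end{itemize}
Let $\langle\gl_n\colon n<N\rangle$ be the stem of $q$. Since $q\leq p'$, we have
\begin{equation}
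\label{gap}
d_b(\gl_n)\leq d_a(\gl_n)-1\quad\text{whenever }N_1\leq n<N.
\end{equation}

The set $E\cap S_t$ increases with $t$ and takes finitely many values. So there are rationals $a<c'<b'<b$ such that $E\cap S_{c'}=E\cap S_{b'}$. Choose $\pi\in\aut(\Q)$ which is the identity on $(-\infty,a]$ and sends $c$ to $c'$. For each $d<N$, use Proposition~\ref{keyproposition}(4) to find a bounded automorphism $g_d$ which is the identity on $S_a[d]$ and maps $S_{c'}\setminus S_a[d]$ into $S_{b'}[d-1]\setminus S_{c'}$. Write $d(\gl)=0$ if $|\gl|<N_0$, and $d(\gl)=d_a(\gl)$ otherwise. Define $\gamma\in\Gamma$ by
\[
\gamma(\gl,x)=\begin{cases}(\gl,\ g_{d(\gl)}\pi x)&\text{if }|\gl|<N,\\ (\pi''\gl,\ \pi x)&\text{if }|\gl|\geq N.\end{cases}
\]
Since $\pi$ fixes $S_a$ pointwise, $\gamma$ is $a$-trivial at all $n<N_0$ and $a$-tame with sign $0$ at all $n$. Thus $\gamma\in\Delta$.

\begin{claim}
The conditions $q$ and $\gamma\cdot q$ are compatible.
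\end{claim}

\begin{proof}
They are basic sets of length $N$ with the same stem, and together they use at most $N$ intervals. By (P2), it is enough to show that for $n<N$ and $x\in E$, the vertex $\gamma_{\gl_n}x$ either equals $x$ or lies outside $E$. Write $d=d(\gl_n)$. If $x\in S_a[d]$, then $\gamma_{\gl_n}x=x$. Otherwise $\pi x\in S_{c'}\setminus S_a[d]$, so $\gamma_{\gl_n}x\in S_{b'}\setminus S_{c'}$. This set is disjoint from $E$.
\end{proof}

\noindent Let $r=q\cap\gamma\cdot q$. Let $\Sigma_0$ consist of the elements of $\Sigma$ with sign $0$ at every $n<N$. This is a subgroup of index at most $2^N$.

\begin{claim}
\label{fixclaim}
If $\delta\in\Sigma_0$ and $n<N$, then $\delta_{\gl_n}$ is the identity on $\gamma_{\gl_n}S_c$.
\end{claim}

\begin{proof}
With $d=d(\gl_n)$, we have
\[\gamma_{\gl_n}S_c=g_dS_{c'}\subseteq S_a[d]\cup S_{b'}[d-1]\subseteq S_b[d-1].\]
If $n<N_1$, then $\delta_{\gl_n}$ is the identity on all of $S_b$. If $n\geq N_1$, then $d=d_a(\gl_n)$, so (\ref{gap}) gives $S_b[d-1]\subseteq S_b[d_b(\gl_n)]$. The map $\delta_{\gl_n}$ is the identity on the latter set because the sign of $\delta$ at $n$ is $0$.
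\end{proof}

\noindent Suppose now that $\delta\in\Sigma_0$ and $\delta\cdot r$ is compatible with $r$. Comparing the stems, we see that $\delta\gl_n=\gl_n$ for all $n<N$. Let $\theta$ agree with $\delta$ on the pairs $(\gl,x)$ such that $|\gl|\geq N$ or $\gl\in\{\gl_n\colon n<N\}$, and let it fix all other pairs. Then $\theta\in\Gamma$. The elements $\theta$ and $\delta$ act in the same way on every point of $r$, and so on every condition below $r$.

Finally, $\gamma^{-1}\theta\gamma$ is $c$-trivial at all $n<N$ by Claim~\ref{fixclaim}. It is $c$-tame at all $n\geq N$ by Proposition~\ref{normalproposition}(1), since $\pi(c)<b$. Therefore $\theta\in\gamma\Theta\gamma^{-1}$. This shows that $\Sigma$ is virtually contained in $\gamma\Theta\gamma^{-1}$ at $r$.
\end{proof}

\begin{theorem}
\label{russelltheorem}
Every symmetric extension by $\langle P,\Gamma,\F\rangle$ contains a Russell sequence of elements of $V_{\gw+\gw}$.
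\end{theorem}

\begin{proof}
For $\gl\in[\Q]^n$, let $O_\gl\in P$ be the set of points of $Z$ with $\gl_n=\gl$. For each $n$, these conditions form a maximal antichain. For $x\in A_0$ and $j\in\gw$, let $O_{\gl xj}\in P$ be the set of points of $O_\gl$ with $u_n(x,j)=1$. Define names by recursion on the level:
\begin{align*}
\dot v(\gl,x)&=\{\langle\check j,O_{\gl xj}\rangle\colon j\in\gw\}&&\text{for }x\in A_0,\\
\dot v(\gl,y)&=\{\langle\dot v(\gl,x),Z\rangle\colon x\in A_k\text{ is adjacent to }y\}&&\text{for }y\in A_{k+1}.
\end{align*}
By induction on the level, $\gamma\cdot\dot v(\gl,x)=\dot v(\gamma\gl,\gamma_\gl x)$ for all $\gamma\in\Gamma$. If $x\in S_a$, then $H(a,|\gl|+1)$ fixes $\dot v(\gl,x)$. So all these names belong to $\hs$, and they name elements of $V_{\gw+\gw}$.

The condition $O_\gl$ forces the map $x\mapsto\dot v(\gl,x)$ to be injective on every level. For level $0$ this is a density argument, and the induction step is Proposition~\ref{keyproposition}(2). Therefore
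\[\dot K_n=\{\langle\dot v(\gl,\gs^ey_n),O_\gl\rangle\colon\gl\in[\Q]^n,\ e\in2\}\]
names a two-element set. Since $y_n\in S_0[d_0(\gl)]$ for all $\gl\in[\Q]^n$, the group $H(0,0)$ fixes every name $\dot K_n$. Hence the sequence of these pairs belongs to the symmetric extension.

Suppose towards a contradiction that $\dot f\in\hs$, and $p$ forces that $\dot f$ is a function on an infinite subset of $\gw$ with $\dot f(n)\in\dot K_n$ for all $n$ in its domain. Let $H(a,N_0)\subseteq\stab(\dot f)$. By (P1), we may assume that $p$ is a basic set of length $N_1\geq N_0$ with $(a,a+1)$ among its intervals. Find $n\geq N_1$, $\gl\in[\Q]^n$, $e\in2$, and a condition $q\leq p,O_\gl$ such that
\[q\Vdash\dot f(\check n)=\dot v(\gl,\gs^ey_n).\]
We may assume that $q$ is a basic set whose length exceeds both $n$ and the number of its intervals. Since $q\leq p$, the number $d=d_a(\gl)$ is positive.

Let $E\subset A_0$ be the finite set of vertices mentioned in $q$, and choose $c\geq a$ with $E\subseteq S_c$. By Proposition~\ref{keyproposition}(4), there is a bounded automorphism $g$ which is the identity on $S_a[d]$ and moves $S_c\setminus S_a[d]$ out of $S_c$. Define $\gamma\in\Gamma$ as follows. It fixes every finite subset of $\Q$; $\gamma_\gl=g\gs$; $\gamma_{\gl'}=\gs$ for the other sets $\gl'\in[\Q]^n$; and $\gamma_{\gl'}=\id$ if $|\gl'|\neq n$. Then $\gamma\in H(a,N_0)$, and its sign at $n$ is $1$.

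Consider a vertex $x\in E$. If $x\in S_a[d]$, then $\gs x=x$ because the level of $x$ is $0<d$, and so $\gamma_\gl x=x$. Otherwise $\gs x\in S_c\setminus S_a[d]$, and so $\gamma_\gl x\notin E$. By (P2), $q$ and $\gamma\cdot q$ are compatible. However,
\[\gamma\cdot q\Vdash\dot f(\check n)=\dot v(\gl,\gs^{e+1}y_n).\]
A common lower bound of $q$ and $\gamma\cdot q$ thus forces two distinct values for $\dot f(\check n)$, a contradiction.
\end{proof}

\noindent Theorems~\ref{pliabletheorem} and~\ref{russelltheorem} together prove Theorem~\ref{theoremC}.

\section{Consequences of well-ordered multiple choice}
\label{finalsection}

It remains to prove Theorem~\ref{theoremD}. The argument for its first item adapts Jensen's proof that well-ordered choice implies DC \cite[Chapter 8]{jech:choice}. The other two items adapt the proof that multiple choice implies the Axiom of Choice in ZF \cite[Chapter 9]{jech:choice}.

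\begin{theorem}
\label{dmctheorem}
\textnormal{(ZF)} $\womc$ implies DMC.
\end{theorem}

\begin{proof}
Assume $\womc$, and suppose that a relation $R$ on $X$ is a counterexample to DMC. Call a set $Y\subseteq X$ \emph{thin} if it is the union of a transfinite sequence $\langle Y_\xi\rangle$ of finite sets.

\begin{claim}
Every nonempty thin set $Y$ has an element with no $R$-successor in $Y$.
\end{claim}

\begin{proof}
Otherwise, for $x\in Y$ let $s(x)$ be the set of $R$-successors of $x$ in $Y_\xi$, where $\xi$ is least such that there are any. Let $F_0$ be a singleton subset of $Y$, and let $F_{n+1}=\bigcup_{x\in F_n}s(x)$. This sequence satisfies the conclusion of DMC for $R$.
\end{proof}

\noindent Subsets of thin sets are thin. The claim therefore allows us to define, on every thin set $Y$, the rank function
\[\rho_Y(x)=\sup\{\rho_Y(y)+1\colon y\in Y,\ x\mathrel{R}y\}.\]
By induction on rank, $\rho_Y(x)\leq\rho_{Y'}(x)$ whenever $x\in Y\subseteq Y'$ and $Y'$ is thin.

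\begin{claim}
For every $x\in X$, the set $O_x=\{\rho_Y(x)\colon Y$ is thin and $x\in Y\}$ has a largest element.
\end{claim}

\begin{proof}
Let $\mu$ be the Hartogs number of $[X]^{<\aleph_0}$. Every thin set is the union of a $\mu$-sequence of finite sets. For $\ga\in O_x$, let $C_\ga$ be the set of those $\mu$-sequences of finite subsets of $X$ whose union $Y$ contains $x$ and satisfies $\rho_Y(x)=\ga$. Use $\womc$ to choose nonempty finite sets $D_\ga\subseteq C_\ga$. The sets $\bigcup_{s\in D_\ga}s(\xi)$, for $\ga\in O_x$ and $\xi\in\mu$, are finite. Their union $Y^*$ is therefore thin, and $\rho_{Y^*}(x)\geq\ga$ for all $\ga\in O_x$.
\end{proof}

\noindent Write $\rho(x)=\max O_x$. Suppose that $x\mathrel{R}y$, and let $Y$ be a thin set with $\rho_Y(y)=\rho(y)$. Then $\rho(x)\geq\rho_{Y\cup\{x\}}(x)>\rho_{Y\cup\{x\}}(y)\geq\rho(y)$. An element of $X$ with the least value of $\rho$ thus has no $R$-successor, a contradiction.
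\end{proof}

\begin{theorem}
\textnormal{(ZF)} Assume $\womc$. Then
\begin{enumerate}
\item for every $k\in\gw$, every well-orderable family of nonempty subsets of $V_{\gw+k}$ has a choice function;
\item if every countable family of nonempty finite sets has a choice function, then so does every well-orderable family of nonempty sets.
\end{enumerate}
\end{theorem}

\begin{proof}
By $\womc$, in both items it is enough to consider a family $\langle F^0_\ga\colon\ga\in\kappa\rangle$ of nonempty finite sets. Say that $F'$ \emph{separates} $F$ if distinct elements of $F$ have distinct intersections with $F'$. A finite set $F$ is separated by some finite subset of $\bigcup F$, and a superset of a separating set is again separating. So, for any $\kappa$-sequence of finite sets $F_\ga$, $\womc$ provides finitely many finite separating subsets of each $\bigcup F_\ga$. Taking their unions, we obtain a $\kappa$-sequence of finite separating sets.

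For (1), repeat this $k$ times to get finite sets $F^j_\ga\subseteq V_{\gw+k-j}$ for $j\leq k$ such that $F_\ga^{j+1}$ separates $F_\ga^j$. A fixed well-ordering of $V_\gw$ orders all the sets $F_\ga^k$. A linear ordering of $F_\ga^{j+1}$ induces one of $F_\ga^j$, by comparing the intersections with $F_\ga^{j+1}$ lexicographically. Choose the least element of each $F_\ga^0$.

For (2), note first that DC holds. Indeed, DMC holds by Theorem~\ref{dmctheorem}. The union of the finite sets it provides is countable by the assumption of (2), and so an infinite $R$-chain can be found in that union. Use DC to find finite sets $F_\ga^j$ for $j\in\gw$ and $\ga\in\kappa$, all contained in one level of the cumulative hierarchy, such that $F_\ga^{j+1}$ contains and separates $F_\ga^j$.

Fix $\ga$ and let $Y=\bigcup_jF_\ga^j$. For $x\in Y$, let $j(x)$ be least such that $x\in F_\ga^{j(x)}$. By recursion on $\gb$, define a well-ordering $<_\gb$ of $Y\cap V_\gb$ as follows. Compare distinct elements $x,y$ first by the pairs $\langle j(x),\rk(x)\rangle$ and $\langle j(y),\rk(y)\rangle$, lexicographically. If these pairs are equal, put $x<_\gb y$ when the $<_{\rk(x)}$-least element of $(x\mathbin{\triangle}y)\cap Y$ belongs to $y$. Since $Y$ separates itself, this is a linear ordering. Every element has finitely many predecessors, so it is a well-ordering. The definition is uniform in $\ga$, so we can again choose the least element of each $F^0_\ga$.
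\end{proof}

\noindent Now form a symmetric extension of a model of ZFC by the system of Section~\ref{modelsection}. It satisfies $\womc$ by Theorems~\ref{theoremB} and~\ref{pliabletheorem}, and DMC by Theorem~\ref{dmctheorem}. It contains a Russell sequence by Theorem~\ref{russelltheorem}. Since ZFC is consistent relative to ZF, Theorem~\ref{theoremA} follows.

\begin{corollary}
Suppose that ZF is consistent. Then ZF, $\womc$, CMC, DMC, Urysohn's lemma, and the Baire category theorem for compact Hausdorff spaces do not jointly imply any of the following:
\begin{enumerate}
\item every countable family of two-element sets has a choice function;
\item every Dedekind-finite set is finite;
\item countable choice;
\item DC, or the Baire category theorem for complete metric spaces.
\end{enumerate}
\end{corollary}

\begin{proof}
In the model of Theorem~\ref{theoremA}, CMC is a special case of $\womc$, and the two topological statements follow from DMC by \cite{blass} and \cite{fossy}. The Russell sequence $\langle K_n\colon n\in\gw\rangle$ refutes (1), and with it (3) and DC. By \cite{blair}, the Baire category theorem for complete metric spaces fails as well. Finally, the set $\bigcup_n(\{n\}\times K_n)$ is infinite, and an injection of $\gw$ into it would yield a choice function on an infinite subsequence. This refutes (2).
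\end{proof}

\begin{thebibliography}{99}

\bibitem{blair}
C. E. Blair. The Baire category theorem implies the principle of dependent choices. \emph{Bull. Acad. Polon. Sci. S{\'e}r. Sci. Math. Astronom. Phys.}, 25:933--934, 1977.

\bibitem{blass}
A. Blass. Injectivity, projectivity, and the axiom of choice. \emph{Trans. Amer. Math. Soc.}, 255:31--59, 1979.

\bibitem{chang}
C. C. Chang and H. J. Keisler. \emph{Model Theory}. North-Holland, third edition, 1990.

\bibitem{fossy}
J. Fossy and M. Morillon. The Baire category property and some notions of compactness. \emph{J. London Math. Soc. (2)}, 57:1--19, 1998.

\bibitem{herrlich}
H. Herrlich. \emph{Axiom of Choice}. Lecture Notes in Mathematics 1876. Springer, 2006.

\bibitem{howard}
P. Howard and J. E. Rubin. \emph{Consequences of the Axiom of Choice}. Mathematical Surveys and Monographs 59. American Mathematical Society, 1998.

\bibitem{jech:choice}
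T. Jech. \emph{The Axiom of Choice}. North-Holland, 1973.

\bibitem{laver}
R. Laver. Linear orders in $(\omega)^\omega$ under eventual dominance. In \emph{Logic Colloquium '78}, pages 299--302. North-Holland, 1979.

\bibitem{levy}
A. L{\'e}vy. Axioms of multiple choice. \emph{Fund. Math.}, 50:475--483, 1962.

\bibitem{monro}
G. P. Monro. Models of ZF with the same sets of sets of ordinals. \emph{Fund. Math.}, 80:105--110, 1973.

\bibitem{plotkin}
J. M. Plotkin. Generic embeddings. \emph{J. Symbolic Logic}, 34:388--394, 1969.

\bibitem{young}
J. Young and J. Zapletal. Nonarchimedean groups and the axiom of choice. arXiv:2606.23618, 2026.

\bibitem{zapletal}
J. Zapletal. Dynamical ideals and the axiom of choice. arXiv:2404.10612, 2024.

\end{thebibliography}

\end{document}
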